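\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathrsfs}

\newcommand{\ms}[1]{\mathscr #1}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\renewcommand{\P}{\mathbf P}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\alg}{\mathfrak{Alg}}
\newcommand{\shom}{\ms H\!om}
\newcommand{\sumd}{\sideset{}{'}\sum}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\coker}{coker}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lems}{Lemma}[subsection]
\newtheorem{props}[lems]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{paras}[lems]{}
\newtheorem{examples}[lems]{Example}

\title{Projective moduli of coherent algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

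\begin{abstract}
We show that the stack of pure coherent algebras on a projective scheme, or on a tame projective Deligne--Mumford stack, has a natural semistable locus, which has a projective moduli space once the Hilbert polynomial is fixed. The base is any Noetherian scheme, and the product need not be commutative, associative or unital. The semistable commutative rings are the equidimensional branchvarieties of Alexeev and Knutson, and every order in a division algebra is stable. This gives projective compactifications of the moduli of orders in all dimensions and characteristics, in which the center, the Brauer class and the ramification are free to vary.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{lieblich}, Lieblich proves that coherent algebras with proper support form an Artin stack, and he finds the branchvarieties of Alexeev and Knutson \cite{ak} inside it as the open substack of reduced commutative rings. The ambient stack is in general neither separated nor quasi-compact, even for a fixed Hilbert polynomial. For equidimensional commutative rings on a projective scheme, reducedness repairs both defects and gives a proper stack. Halpern-Leistner, Fernandez Herrero, Jones and Ramkumar \cite{hhjr} have shown that in characteristic $0$ its coarse space is projective.

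The proof of algebraicity does not need commutativity, and the noncommutative part of the stack is where moduli of orders live \cite{kl}. The proof of properness does need it: the limit of a family of branchvarieties is an integral closure, and the integral elements of a noncommutative ring do not form a subring. The compactifications known in the noncommutative setting prescribe the generic structure of the algebra. Artin and de Jong \cite{adj} and Lieblich \cite{lieblich-pgl} compactify moduli of Azumaya algebras. Kulkarni and Lieblich \cite{kl} treat maximal orders on a smooth surface with a fixed terminal Brauer class of order invertible on the base, and they point out that a full theory should allow the surface to become singular. G\'omez and Sols \cite{gs} treat sheaves of Lie algebras on a smooth complex variety which are semisimple outside codimension $2$.

We will show that none of these restrictions is needed. A single inequality selects, among all pure coherent algebras, an open substack with a projective moduli space. This is the analogue for algebras of the theorem of Gieseker, Maruyama and Simpson on sheaves.

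Throughout, $S$ is a Noetherian scheme and $Y\to S$ is a separated tame Deligne--Mumford stack of finite type whose coarse space is a closed subscheme of $\P^N_S$. We write $\pi:Y\to\P^N_S$ for the resulting map. We assume given a generating sheaf $\ms E$ on $Y$ in the sense of \cite{os}; one exists when $Y$ is a global quotient. For a sheaf $E$ we set $\Phi E=\pi_*\shom(\ms E,E)$, and on a geometric fiber we let $P_E$ be the Hilbert polynomial of $\Phi E$. The main case is that of a closed subscheme $Y\subset\P^N_S$ with $\ms E=\ms O_Y$, where $\Phi$ can be ignored. Polynomials are ordered by their values at large integers.

\begin{defn}\label{D:ss}
A \emph{coherent algebra} on a geometric fiber $Y_k$ is a coherent sheaf $A$ with an $\ms O$-linear product $A\otimes A\to A$. A \emph{filtration} $F$ of $A$ is a decreasing sequence of coherent subsheaves $F^i$, $i\in\Z$, with $F^i=A$ for $i\ll0$ and $F^i=0$ for $i\gg0$. It is \emph{trivial} if $F^0=A$ and $F^1=0$, and \emph{multiplicative} if $F^iF^j\subset F^{i+j}$ for all $i,j$. Its \emph{weight} is the polynomial
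$$w_F=\sum_i i\,P_{\gr^i_FA}.$$
The algebra $A$ is \emph{semistable} if it is a pure sheaf and $w_F\preceq0$ for every multiplicative filtration $F$. It is \emph{stable} if in addition equality holds only for the trivial filtration.
\end{defn}

Fix a polynomial $P$ of degree $d\ge1$ with leading coefficient $r/d!$. Let $\alg_P$ be the stack of flat, finitely presented families of coherent algebras on $Y/S$ with Hilbert polynomial $P$. On a quasi-compact open substack, let $\lambda_m$ (for $m\gg0$) be the line bundle with fiber $\det H^0(\Phi A(m))$ at $A$. Our main result is the following.

\begin{thm}\label{T:main}
\begin{enumerate}
\item The semistable algebras form an open substack $\alg_P^{ss}\subset\alg_P$ of finite type over $S$. It has an adequate moduli space $M_P$ which is projective over $S$.
\item Semistable algebras $A$ and $A'$ on $Y_k$ have the same image in $M_P$ if and only if they have multiplicative filtrations $F$ and $F'$ of weight $0$ such that $\gr_FA\cong\gr_{F'}A'$ as algebras.
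\item The stable algebras form the preimage of an open subscheme of $M_P$. This stack has finite diagonal, and the open subscheme is its coarse space.
\item If $\eps$ is rational, $0<\eps<2^{-d-5}r^{-4}$, and $n\gg m\gg0$, then a power of $\lambda_n^{P(m)}\otimes\lambda_m^{-(1+\eps)P(n)}$ descends to an $S$-ample line bundle on $M_P$.
\end{enumerate}
Each of the conditions ``associative'', ``commutative'', ``Lie'' and ``unital'' defines a closed substack of $\alg^{ss}_P$, and \textup{(1)--(4)} hold for the algebras satisfying any set of these conditions.
\end{thm}

The difficulty is that products on a given sheaf form an affine space, so the obvious parameter space is not projective. We instead record the product in a Quot scheme: if $\ms V\to A$ is a surjection, we view $A$ as a quotient of $\ms V\oplus(\ms V\otimes\ms V)$. We then perturb Simpson's linearization by a small character. The second summand makes every non-multiplicative filtration harmless, and the character produces the inequality in \ref{D:ss}.

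\begin{thm}\label{T:assoc}
Let $A$ be a pure associative unital algebra on $Y_k$. If $A$ is semistable, it has no nonzero nilpotent ideal. If $A$ has no nonzero nilpotent local section, it is stable. In particular, a commutative $A$ is semistable if and only if it is stable, if and only if it is the structure sheaf of a branchvariety.
\end{thm}

When $Y$ is a scheme, \ref{P:parabolic} gives a complete criterion in terms of flags in the simple modules of the generic algebra. The commutative case of \ref{T:main} recovers the equidimensional case of the properness theorem of \cite{ak} and the projectivity theorem of \cite{hhjr}. Our proof uses neither, and it never normalizes anything. Unlike \cite{ak} and \cite{lieblich}, we do not treat algebras with components of different dimensions.

For the last statement, let $Y$ be a scheme. By a \emph{division order} on $Y_k$ we mean a torsion free coherent associative unital algebra on an integral closed subscheme of $Y_k$ whose generic stalk is a division ring.

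\begin{thm}\label{T:orders}
The division orders with Hilbert polynomial $P$ on the geometric fibers of $Y/S$ are stable. They form a bounded family, their automorphism group schemes are finite, and non-isomorphic ones give distinct points of the projective scheme $M_P$.

Let $R$ be a discrete valuation ring over $S$ with fraction field $K$, and let $A_K$ be an algebra on $Y_K$ which is geometrically a division order with Hilbert polynomial $P$. After a finite extension of $K$ and a corresponding extension of $R$, it extends to a flat family of associative unital algebras whose geometric special fiber is semistable, and so has no nonzero nilpotent ideal. If this fiber is stable, the semistable extension is unique up to unique isomorphism.
\end{thm}

There is no hypothesis here on the singularities of the center, the ramification or the residue characteristic. In particular, the limit of an order can be a commutative branchvariety (see \ref{E:quantum}), so the two kinds of objects belong in the same moduli space.

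\section*{Acknowledgments}

Several ideas come from earlier work. The plan of the construction, including the passage to a pure hull, is Simpson's \cite{simpson}, with the estimates of Langer \cite{langer1,langer2}. The use of $\Phi$ to carry it to stacks follows Olsson and Starr \cite{os} and Nironi \cite{nironi}. Definition \ref{D:ss} is that of G\'omez and Sols \cite{gs} for Lie algebra sheaves, with their requirement that the filtration be balanced removed. Related conditions appear for graded algebras in \cite{bn} and for finite-dimensional Lie algebras in \cite{lauret}. Subsection \ref{S:bounded} is modeled on the study of decorated sheaves with large stability parameter in \cite{schmitt} and \cite{glss}. In particular, the use of an associated graded object in \ref{P:witness} adapts an argument of \cite{glss}.

\section{The stack of semistable algebras}

In this section we prove \ref{T:main}. The letter $k$ denotes a variable algebraically closed field over $S$. A \emph{constant} depends only on $Y$, $\pi$, $\ms E$ and $P$. We write $x_+=\max(x,0)$.

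\subsection{Estimates for pure sheaves}

\begin{paras}
Since $Y$ is tame, $\pi_*$ is exact, preserves coherence and flatness, commutes with base change, and satisfies the projection formula for all quasi-coherent sheaves. Since $\ms E$ is generating, $\pi^*\Phi E\otimes\ms E\to E$ is always surjective (see \cite[\S\S4--5]{os}). Thus $\Phi$ is exact and faithful, and $E$ is pure of dimension $d$ if and only if $\Phi E$ is. From now on, \emph{pure} means pure of dimension $d$. A subsheaf of a pure sheaf is \emph{saturated} if the quotient is pure or zero.

For a sheaf $E$ of dimension at most $d$, let $r(E)$ be the coefficient of $t^d/d!$ in $P_E(t)$. If $r(E)>0$, define the slope $\mu(E)$ by
$$P_E(t)=r(E)\Bigl(\frac{t^d}{d!}+\Bigl(\mu(E)+\frac{d+1}2\Bigr)\frac{t^{d-1}}{(d-1)!}+\cdots\Bigr).$$
Then $r(E)\mu(E)\in\Z$, and on $\P^d$ this is the usual slope. Let $\mu_P$ be the slope of a sheaf with Hilbert polynomial $P$. A pure sheaf has a Harder--Narasimhan flag for the slope, compatible with direct sums. We put $\tau(E)=\mu_{\max}(E)-\mu_{\min}(E)$.

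Set $\Gamma_m(E)=\Hom(\ms E(-m),E)=H^0(\Phi E(m))$ and $h_m(E)=\dim\Gamma_m(E)$. We call $E$ \emph{$m$-regular} if $\Phi E$ is. In that case $h_m(E)=P_E(m)$, and $\Gamma_m(E)\otimes\ms E(-m)\to E$ is surjective. A class of sheaves is \emph{bounded} if its members have finitely many Hilbert polynomials and are $m$-regular for a single $m$.
\end{paras}

\begin{paras}\label{N:facts}
We use four results about sheaves on projective space. They hold uniformly in $k$.
\begin{enumerate}
\item Pure sheaves with fixed Hilbert polynomial and $\mu_{\max}$ bounded above form a bounded class \cite[Theorem 4.4]{langer1}.
\item In a bounded class of pure sheaves, the saturated subsheaves with slope bounded below form a bounded class \cite[Lemme 2.5]{fga}.
\item A torsion free sheaf $M$ of rank at most $r$ on $\P^d_k$ satisfies $h^0(M)\le r(M)(\mu_{\max}(M)+c_0)_+^d/d!$, where $c_0$ depends only on $r$ and $d$ \cite[Theorem 3.3]{langer2}.
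\item If $M\otimes M'\to M''$ is a nonzero map and $M,M',M''$ are torsion free on $\P^d_k$, then $\mu_{\min}(M)+\mu_{\min}(M')\le\mu_{\max}(M'')$.
\end{enumerate}
The last statement is the tensor product theorem for slope semistability. In characteristic $0$, see \cite[Theorem 3.1.4]{hl}. In characteristic $p$, semistable sheaves on $\P^d$ are strongly semistable because the tangent bundle is globally generated, and the theorem holds for strongly semistable sheaves \cite[Corollary 2.5, Theorem 6.1]{langer1}.
\end{paras}

\begin{lems}\label{L:estimates}
There is a constant $c>0$ such that the following hold for all pure sheaves $E,E',E''$ on $Y_k$ with $r(E),r(E'),r(E'')\le r$.
\begin{enumerate}
\item $\mu_{\max}(\Phi E)\le\mu_{\max}(E)+c$.
\item $h_m(E)\le r(E)(m+\mu_{\max}(E)+c)_+^d/d!$ for all $m$.
\item If there is a nonzero map $E\otimes E'\to E''$, then $\mu_{\min}(E)+\mu_{\min}(E')\le\mu_{\max}(E'')+c$.
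\end{enumerate}
\end{lems}
\begin{proof}
Choose $e\ge1$ so that $\Phi(\ms E)(e)$ and $\Phi(\ms E\otimes\ms E)(e)$ are globally generated on all fibers. Choose coordinates on $\P^N_k$ so that $x_0,\dots,x_d$ have no common zero on the three supports. Let $q$ be the projection to $\P^d_k$ that they define, and put $\Psi=q_*\Phi$. Then $\Psi E$ is torsion free with Hilbert polynomial $P_E$.

The coordinates act as maps $\Psi E\to\Psi E(1)$, and the sections of $\Phi(\ms E)(e)$ act by precomposition as maps $\Psi E\to\Psi E(e)$. A subsheaf $M\subset\Psi E$ preserved by all these maps has the form $\Psi E_1$ with $E_1\subset E$. Indeed, $M=q_*M_1$ for a $\Phi(\ms E)$-submodule $M_1\subset\Phi E$. If $E_1$ is the image of $\pi^*M_1\otimes\ms E\to E$, then $\Phi E_1$ is the image of $M_1\otimes\Phi(\ms E)\to\Phi E$, which is $M_1$.

If two consecutive Harder--Narasimhan slopes of $\Psi E$ differ by more than $e$, the corresponding step of the flag is preserved by these maps. When $E$ is slope semistable this cannot happen, so all the slopes of $\Psi E$ lie within $re$ of $\mu(E)$. For general $E$ it follows that
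$$\mu_{\min}(E)-re\le\mu_{\min}(\Psi E),\qquad\mu_{\max}(\Psi E)\le\mu_{\max}(E)+re.$$
This gives (1), and together with \ref{N:facts}(3) it gives (2).

For (3), compose the given map with the surjection $\pi^*(\Phi E\otimes\Phi E')\otimes\ms E\otimes\ms E\to E\otimes E'$ and apply $\Phi$. We get a nonzero map $\Phi E\otimes\Phi E'\otimes\Phi(\ms E\otimes\ms E)\to\Phi E''$, and hence a nonzero map $\Phi E\otimes\Phi E'\to\Phi E''(e)$. As $q$ is affine, this gives a nonzero map $\Psi E\otimes\Psi E'\to\Psi E''(e)$. Now apply \ref{N:facts}(4).
\end{proof}

\subsection{Filtrations}

\begin{paras}
Let $F$ be a filtration of a sheaf $A$ with Hilbert polynomial $P$. Its \emph{jumps} are the $i$ with $\gr_F^i\ne0$. For $i_0\ll0$ we have $w_F=i_0P+\sum_{i>i_0}P_{F^i}$. So if $F^i\subset F'^i$ for all $i$, then $w_F\preceq w_{F'}$, with equality only if $F=F'$. Define $\rho(F)\in\Z$ and $\sigma(F)\in\frac1r\Z$ by
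$$w_F(t)=\frac{\rho(F)}rP(t)+\sigma(F)\frac{t^{d-1}}{(d-1)!}+\text{lower terms}.$$
Thus $\rho(F)=\sum i\,r(\gr_F^i)$. If $A$ is pure and $F$ is saturated (that is, every $F^i$ is saturated), then
\begin{equation}\label{E:sigma}
\sigma(F)=\sum_i i\,r(\gr^i_F)\bigl(\mu(\gr^i_F)-\mu_P\bigr)=\sumd_i r(F^i)\bigl(\mu(F^i)-\mu_P\bigr).
\end{equation}
Here and below, $\sum'$ runs over the $i$ with $0\ne F^i\ne A$. For a filtration $G$ of a finite-dimensional vector space, put $w(G)=\sum i\dim\gr_G^i$. Let $\Gamma_mF$ be the filtration of $\Gamma_m(A)$ by the subspaces $\Gamma_m(F^i)$, and put $h_m(F)=w(\Gamma_mF)$.

Now let $A$ be a pure algebra. The saturation of a multiplicative filtration is multiplicative, because a map to a pure sheaf vanishes if its image has dimension less than $d$. The \emph{defect} $\delta(F)$ of any filtration is the least $\delta\ge0$ such that $F^iF^j\subset F^{i+j-\delta}$ for all $i,j$. The shifted filtration $i\mapsto F^{i+\delta(F)}$ is multiplicative of weight $w_F-\delta(F)P$. Therefore
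\begin{equation}\label{E:defect}
\rho(F)\le r\,\delta(F)\qquad\text{if $A$ is semistable.}
\end{equation}
\end{paras}

\begin{paras}\label{N:test}
Let $A=A_1\supsetneq\dots\supsetneq A_s\supsetneq A_{s+1}=0$ be a flag of saturated subsheaves, and set $r_i=r(A_i/A_{i+1})$. When $A_iA_j\ne0$, let $\kappa(i,j)$ be the largest $l$ with $A_iA_j\subset A_l$. The \emph{type} of the flag consists of $s$, the $r_i$ and the partial function $\kappa$. There are finitely many types, since $r_i\ge1$ and $\sum r_i=r$.

An integral vector $a=(a_1\le\dots\le a_s)$ gives a saturated filtration $F(a)$, whose $x$th term is $A_i$ for the least $i$ with $a_i\ge x$ (and $0$ if there is none). Every saturated filtration arises in this way. The quantities $w_{F(a)}$, $\rho$, $\sigma$ and $h_m$ are linear in $a$, and
$$\rho(a)=\sum r_ia_i,\qquad\delta(a)=\max\bigl(\{0\}\cup\{a_i+a_j-a_{\kappa(i,j)}\}\bigr).$$

For each type, subdivide the cone $\{a_1\le\dots\le a_s\}\subset\R^s$ by the hyperplane $\rho=0$ and by the hyperplanes on which two of the linear forms in this maximum agree. Choose finitely many integral generators for each cone of the subdivision, including all faces. We call the filtrations given by these generators, on flags of the appropriate type, \emph{test filtrations}. Their jumps lie in $[-\beta,\beta]$ for a constant $\beta$.

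Using the smallest cone which contains $a$, we can write $a=\sum t_\nu b_\nu$ with $t_\nu>0$, so that
\begin{itemize}
\item each $F(b_\nu)$ is a test filtration;
\item $\delta(a)=\sum t_\nu\delta(b_\nu)$, so $F(a)$ is multiplicative if and only if all $F(b_\nu)$ are;
\item if $\rho(a)\ge0$, then $\rho(b_\nu)\ge0$ for all $\nu$;
\item each term of $F(a)$ other than $0$ and $A$ is a term of some $F(b_\nu)$.
\end{itemize}
\end{paras}

\subsection{Boundedness}\label{S:bounded}

In this subsection, $A$ is a pure algebra with Hilbert polynomial $P$.

\begin{lems}\label{L:hn}
There is a constant $C_0\ge0$ with the following property. If $\tau(A)>C_0$, then there is a nonconstant integral vector $a$ on the Harder--Narasimhan flag of $A$ such that $F(a)$ is multiplicative, $\rho(a)=0$ and $\sigma(a)>0$. In particular, $A$ is not semistable.
\end{lems}
\begin{proof}
Let $\nu_i=\mu(A_i/A_{i+1})-\mu_P$. The product induces a nonzero map $A_i\otimes A_j\to A_{\kappa(i,j)}/A_{\kappa(i,j)+1}$ whenever $\kappa(i,j)$ is defined. By \ref{L:estimates}(3), $\nu$ lies in the polyhedron
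$$\nu_1\le\dots\le\nu_s,\qquad\sum r_i\nu_i=0,\qquad\nu_i+\nu_j-\nu_{\kappa(i,j)}\le c-\mu_P.$$
This polyhedron depends only on the type of the flag. Let $C_0$ be an upper bound for $\nu_s-\nu_1$ on those of the finitely many polyhedra which are bounded.

If $\tau(A)>C_0$, the polyhedron of $A$ is unbounded, so its recession cone contains a nonzero integral vector $a$. This means that $a$ is nondecreasing with $\rho(a)=\delta(a)=0$. It cannot be constant. Since $\mu(A_i)>\mu_P$ for $2\le i\le s$, formula \eqref{E:sigma} gives $\sigma(a)>0$.
\end{proof}

We also need to know that instability is detected by a bounded class of filtrations.

\begin{props}\label{P:witness}
Put $C_1=r\beta C_0$. If $A$ is not semistable, it has a multiplicative test filtration $F$ with $w_F\succ0$ and $\sigma(F)\ge-C_1$.
\end{props}
\begin{proof}
Saturating a destabilizing filtration and decomposing it as in \ref{N:test}, we find a multiplicative test filtration of positive weight. We may assume that all of these have $\sigma<0$. Then there are multiplicative test filtrations with $\rho>0$, all of them have $\sigma<0$, and those with $\rho=0$ have $\sigma\le0$.

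On the multiplicative test filtrations with $\rho>0$, the ratio $\sigma/\rho$ is negative and has bounded denominator. It therefore attains a maximum $-\gamma$, say at $F$. By \ref{N:test},
\begin{equation}\label{E:gamma}
\sigma(H)+\gamma\rho(H)\le0
\end{equation}
for every saturated multiplicative filtration $H$ of $A$ with $\rho(H)\ge0$.

The algebra $\gr_FA$ is pure with Hilbert polynomial $P$. We claim that $\tau(\gr_FA)\le C_0$. If not, \ref{L:hn} gives a multiplicative filtration $G$ of $\gr_FA$ with $\rho(G)=0$ and $\sigma(G)>0$. Its terms belong to the Harder--Narasimhan flag, so they are graded. Let $A^{i,j}\subset F^i$ be the preimage of $G^j\cap\gr_F^i$. Then $A^{i,j}A^{i',j'}\subset A^{i+i',j+j'}$. Suppose that the jumps of $G$ lie in $[-b,b]$, take an integer $u>3b$, and set
$$H^x=\sum_{|j|\le b,\ ui+j\ge x}A^{i,j}.$$
We have $A^{i,j}=A^{i+1,-b}$ for $j>b$ and $A^{i,j}=A^{i,-b}$ for $j<-b$. Hence $A^{i,j}\subset H^{ui+j}$ whenever $|j|\le2b$, and $H$ is multiplicative. Its graded pieces are the sheaves $\gr_G^j\gr_F^i$, in degree $ui+j$. So $H$ is saturated and $w_H=uw_F+w_G$. But then $\rho(H)>0$ and $\sigma(H)+\gamma\rho(H)=\sigma(G)>0$, contrary to \eqref{E:gamma}.

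By the claim, every nonzero $\gr_F^i$ has slope within $C_0$ of $\mu_P$. Now \eqref{E:sigma} gives $\sigma(F)\ge-r\beta C_0$.
\end{proof}

\subsection{The parameter space}

Fix $\eps$ as in \ref{T:main}(4), and put
$$\eta=\frac{\eps}{2r},\qquad C_2=\max(C_0,2r^2c).$$
Note that $(1+\eps)\eta<\eps/r$. Let $\ms B$ be the class of pure sheaves with Hilbert polynomial $P$ and $\tau\le C_2$. It is bounded by \ref{L:estimates}(1) and \ref{N:facts}(1), and it contains all semistable algebras by \ref{L:hn}.

\begin{lems}\label{L:m}
For all sufficiently large $m$, every $A\in\ms B$ is $m$-regular, and every saturated filtration $F$ of $A$ with jumps in $[-\beta,\beta]$ satisfies one of the following conditions.
\begin{enumerate}
\item[(i)] $\sigma(F)<-C_1$ and $h_m(F)/P(m)<\rho(F)/r$.
\item[(ii)] All $F^i$ are $m$-regular, $h_m(F)=w_F(m)$ has the same sign (positive, negative or zero) as $w_F$, and $|h_m(F)/P(m)-\rho(F)/r|\le\eta$.
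\end{enumerate}
\end{lems}
\begin{proof}
When $A$ is $m$-regular we have
\begin{equation}\label{E:hsum}
h_m(F)-\frac{\rho(F)}rP(m)=\sumd_i\Bigl(h_m(F^i)-\frac{r(F^i)}rP(m)\Bigr),
\end{equation}
and the sum has at most $2\beta$ terms. Let $E\subset A$ be a nonzero subsheaf with $\mu(E)\le\mu_P-C$; every nonzero subsheaf qualifies for $C=-C_2$. Applying \ref{L:estimates}(2) to the Harder--Narasimhan factors of $E$ gives, for large $m$,
$$d!\,h_m(E)\le(r(E)-1)(m+\mu_P+C_2+c)^d+(m+\mu_P-C+c)^d.$$
So there is a constant $c'$, independent of $C$, such that
$$h_m(E)-\frac{r(E)}rP(m)\le(c'-C)\frac{m^{d-1}}{(d-1)!}$$
for all $m$ beyond a bound depending only on $C$.

We can therefore choose $C_3$ so large that, whenever some nonzero $F^i$ has slope at most $\mu_P-C_3$, the sum \eqref{E:hsum} is negative for large $m$ and the second sum in \eqref{E:sigma} is less than $-C_1$. These filtrations satisfy (i). The terms of the remaining filtrations form a bounded class by \ref{N:facts}(2). They give finitely many polynomials $w_F$, and so they satisfy (ii) for large $m$.
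\end{proof}

\begin{paras}\label{N:quot}
Fix $m$ as in \ref{L:m}, so large that $m':=m+\mu_P$ is positive and $P(m)\ge r\,m'^d/d!$. Let $V=\ms O_S^{\oplus P(m)}$ and $\ms V=V\otimes\ms E(-m)$. Let $Q$ be the Quot space of quotients
$$(\phi,\psi):\ms V\oplus(\ms V\otimes\ms V)\twoheadrightarrow E,\qquad P_E=P.$$
By \cite[\S6]{os}, $\Phi$ embeds $Q$ as a closed subscheme of a Quot scheme on $\P^N_S$. So $Q$ is projective over $S$, and $\lambda_n$ is $S$-ample on it for $n\gg0$. The group $\GL(V)$ acts on $Q$ and on $\lambda_n$.

Let $U\subset Q$ be the locus where
\begin{itemize}
\item $E$ is pure and $m$-regular, and $\phi$ induces an isomorphism $V\to\Gamma_m(E)$;
\item $\psi$ factors through the surjection $\phi\otimes\phi:\ms V\otimes\ms V\to E\otimes E$.
\end{itemize}
The first condition is open. The second is then closed, because the vanishing of a map from a coherent sheaf to a flat one is a closed condition on the base (apply \cite[7.7.8]{ega3} after $\Phi$). Thus $U$ is a locally closed subscheme. A point of $U$ is a pure $m$-regular algebra together with a basis of $\Gamma_m$. It follows that $[U/\GL(V)]$ is the open substack of $\alg_P$ of pure $m$-regular algebras, and that $\det V$ corresponds to $\lambda_m$.

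Let $X\subset Q$ be the scheme-theoretic closure of $U$. We linearize the action on $X$ by a positive integral power $L$ of $\lambda_n^{P(m)}\otimes(\det V)^{-(1+\eps)P(n)}$.

Let $x=(\phi,\psi)\in X(k)$ and let $G$ be a filtration of $V_k$. Give $\ms V\otimes\ms V$ the tensor product filtration, and let $\overline G$ be the image filtration on $E$:
$$\overline G^{\,l}=\phi(G^l\ms V)+\sum_{i+j=l}\psi(G^i\ms V\otimes G^j\ms V).$$
Define the polynomial
$$\Delta(G)=w_{\overline G}-(1+\eps)\frac{w(G)}{P(m)}\,P.$$
\end{paras}

\begin{lems}\label{L:hm}
For $n\gg0$, a point $x\in X(k)$ is $L$-semistable if and only if $\Delta(G)\succeq0$ for all $G$. In that case, a one-parameter subgroup has Hilbert--Mumford weight zero at $x$ if and only if its filtration satisfies $\Delta(G)=0$.
\end{lems}
\begin{proof}
The limit of $x$ under a one-parameter subgroup with filtration $G$ is the quotient $\gr_{\overline G}E$. Its Hilbert--Mumford weight is a fixed positive multiple of $\Delta(G)(n)$, by the usual computation \cite[Lemmas 4.4.3 and 4.4.4]{hl}; the character $\det V$ contributes the second term.

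Fix a basis of $V_k$, and let $G$ be given by weights $g=(g_i)\in\Z^{P(m)}$ on it. The hyperplanes on which two of the forms $g_i$ and $g_i+g_j$ agree cut $\R^{P(m)}$ into rational polyhedral cones, and $\Delta(G)$ is linear in $g$ on each. Choose finitely many integral generators for these cones. They do not depend on $x$ or on the basis.

The sheaves $E/\overline G^{\,l}$ are fibers of finitely many coherent sheaves over products of $Q$ with Grassmannians of $V$ and $V\otimes V$. So they have finitely many Hilbert polynomials. Hence the generators give only finitely many polynomials $\Delta(G)$ as $x$ and the basis vary. Take $n$ so large that each of these has the same sign as its value at $n$. Both assertions follow by linearity.
\end{proof}

We fix such an $n$.

\subsection{Comparison of the two notions of semistability}

\begin{props}\label{P:forward}
Let $x\in U(k)$ correspond to a semistable algebra $A$, so that $V_k=\Gamma_m(A)$. Then $\Delta(G)\succeq0$ for all $G$. Equality holds if and only if $G=\Gamma_mF$ for a multiplicative filtration $F$ with $w_F=0$. In that case all $F^i$ are $m$-regular and $\overline G=F$.
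\end{props}
\begin{proof}
We first claim that every saturated filtration $F$ of $A$ satisfies
\begin{equation}\label{E:key}
(1+\eps)\frac{h_m(F)}{P(m)}\le\frac{\rho(F)+\delta(F)}r,
\end{equation}
that equality holds exactly when $F$ is multiplicative with $w_F=0$, and that all $F^i$ are then $m$-regular. Multiplicative filtrations of $A$ have weight $\preceq0$. So by \ref{N:test} it suffices to prove the claim for test filtrations.

If $\delta(F)\ge1$, then \eqref{E:defect} gives $\delta(F)-\eps\rho(F)\ge1-\eps r\ge\eps$. If $\delta(F)=0$ and $\rho(F)<0$, we again have $\delta(F)-\eps\rho(F)\ge\eps$. In both cases \ref{L:m} gives
$$(1+\eps)\frac{h_m(F)}{P(m)}\le(1+\eps)\Bigl(\frac{\rho(F)}r+\eta\Bigr)<\frac{(1+\eps)\rho(F)+\eps}r\le\frac{\rho(F)+\delta(F)}r.$$
By \eqref{E:defect}, the only other case is $\delta(F)=\rho(F)=0$. If $F$ satisfies \ref{L:m}(i), then $h_m(F)<0$ and $w_F\prec0$. If it satisfies \ref{L:m}(ii), its terms are $m$-regular and $h_m(F)$ has the sign of $w_F\preceq0$. This proves the claim.

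Now let $G$ be a filtration of $V_k$, and let $F^i$ be the saturation of $\phi(G^i\ms V)$. Then $G^i\subset\Gamma_m(F^i)$. So $w(G)\le h_m(F)$, with equality only if $G=\Gamma_mF$.

The saturation of $\overline G^{\,l}$ contains $F^l$, and it contains $F^iF^j$ whenever $i+j\ge l$. Suppose that $\delta=\delta(F)>0$, and choose $i,j$ with $F^iF^j\not\subset F^{i+j-\delta+1}$. Since $F^l$ is saturated, we get $r(\overline G^{\,l})>r(F^l)$ for each of the $\delta$ integers $l$ with $i+j-\delta<l\le i+j$. In all cases, therefore, $\rho(\overline G)\ge\rho(F)+\delta(F)$, and
$$\frac{\rho(\overline G)}r\ge\frac{\rho(F)+\delta(F)}r\ge(1+\eps)\frac{h_m(F)}{P(m)}\ge(1+\eps)\frac{w(G)}{P(m)}.$$
If one of these inequalities is strict, then $\Delta(G)\succ0$. Otherwise $F$ is multiplicative, $w_F=0$ and $G=\Gamma_mF$.

Conversely, let $F$ be any multiplicative filtration with $w_F=0$. It is saturated, since otherwise its saturation would have positive weight. By the claim its terms are $m$-regular. So for $G=\Gamma_mF$ we have $\phi(G^i\ms V)=F^i$, $\overline G=F$ and $w(G)=w_F(m)=0$. Thus $\Delta(G)=0$.
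\end{proof}

\begin{props}\label{P:backward}
Every $L$-semistable point $x\in X(k)$ lies in $U$ and corresponds to a semistable algebra.
\end{props}
\begin{proof}
Write $x$ as $(\phi,\psi):\ms V\oplus(\ms V\otimes\ms V)\to E$. We are free to enlarge $k$. The coefficient of $t^d$ in \ref{L:hm} shows that
\begin{equation}\label{E:lead}
(1+\eps)\frac{w(G)}{P(m)}\le\frac{\rho(\overline G)}r\qquad\text{for all $G$.}
\end{equation}

\smallskip
\emph{Step 1: the cokernel of $\phi$ has dimension less than $d$.}
Let $G$ have the single jump $-1$. Then $\rho(\overline G)=-r-r(\coker\phi)$, and \eqref{E:lead} gives $r(\coker\phi)\le\eps r<1$.

\smallskip
\emph{Step 2: construction of a pure algebra.}
Since $U$ is dense in $X$, after enlarging $k$ we can find a discrete valuation ring $R$, with residue field $k$ and fraction field $K$, and a point $(\phi_R,\psi_R,E_R)\in X(R)$ which lifts $x$ and has generic point in $U$. In particular $E_K$ is a pure algebra. Let $Z\subset Y_k$ be a closed subset of dimension less than $d$ outside which $\phi$ is surjective and $E$ is pure. Let $\iota:Y_R\setminus Z\to Y_R$ be the inclusion.

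On $Y_R\setminus Z$ the map $\phi_R$ is surjective. We have $\phi_R(v)\phi_R(v')=\psi_R(v\otimes v')$ in $E_K$ for local sections $v,v'$ of $\ms V$. So $\iota^*E_R$ is closed under the product of $E_K$. Therefore $A_R=\iota_*\iota^*E_R$ is an $R$-flat quasi-coherent algebra which contains $E_R$ and has generic fiber $E_K$.

To see that $A_R$ is coherent, choose a linear projection $q$ to $\P^d_R$ whose center misses the support of $\Phi E_R$. The sheaves $q_*\Phi E_R\subset q_*\Phi A_R$ are torsion free, and they agree outside $q\pi(Z)$, which has codimension at least $2$. So the second lies in the reflexive hull of the first. Hence $\Phi A_R$ is coherent, and so is its quotient sheaf $A_R$ of $\pi^*\Phi A_R\otimes\ms E$.

Put $A=A_R\otimes_Rk$. It has Hilbert polynomial $P$ by flatness, and it is pure because it embeds in $\iota_*\iota^*E$. The natural map $\theta:E\to A$ is an isomorphism outside $Z$, and $\theta\psi(v\otimes v')=\theta\phi(v)\cdot\theta\phi(v')$. Let $\alpha:V_k\to\Gamma_m(A)$ be the map induced by $\theta\phi$.

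\smallskip
\emph{Step 3: an inequality for multiplicative filtrations of $A$.}
Suppose that $F$ is multiplicative and that $\alpha(G^i)\subset\Gamma_m(F^i)$ for all $i$. Then $\theta(\overline G^{\,i})\subset F^i$, so $\rho(\overline G)\le\rho(F)$, and \eqref{E:lead} gives
\begin{equation}\label{E:mult}
(1+\eps)\frac{w(G)}{P(m)}\le\frac{\rho(F)}r.
\end{equation}
Taking $F$ trivial and $G^0=V_k$, $G^1=\ker\alpha$, $G^2=0$, we see that $\alpha$ is injective.

For any multiplicative $F$ we may now take $G^i=\alpha^{-1}\Gamma_m(F^i)$. Then $\dim G^i\ge P(m)-h_m(A/F^i)$. For a subsheaf $A'\subset A$ put
$$D(A')=\frac{r(A/A')}r-\frac{h_m(A/A')}{P(m)}.$$
Computing as in \eqref{E:hsum}, we get $w(G)/P(m)\ge\rho(F)/r+\sum'D(F^i)$. So \eqref{E:mult} implies
\begin{equation}\label{E:deficit}
(1+\eps)\sumd_iD(F^i)\le-\frac{\eps\rho(F)}r.
\end{equation}

\smallskip
\emph{Step 4: $A$ belongs to $\ms B$.}
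Suppose that $\tau=\tau(A)>C_2$. Let $A_1\supsetneq\dots\supsetneq A_s$ be the Harder--Narasimhan flag, with $r_j$ and $\nu_j$ as in \ref{L:hn}, and put $y_j=(\nu_j+c)/m'$. By \ref{L:estimates}(2) and the choice of $m$,
\begin{equation}\label{E:D}
rD(A_{i+1})\ge\sum_{j\le i}r_j\bigl(1-(1+y_j)_+^d\bigr)\qquad(1\le i<s).
\end{equation}
Since $\sum r_j\nu_j=0$, both $-\nu_1$ and $\nu_s$ are at least $\tau/r$. Considering separately the cases $\nu_i\le0$ and $\nu_i>0$, we find that
\begin{equation}\label{E:polygon}
-\sum_{j\le i}r_j\nu_j=\sum_{j>i}r_j\nu_j\ge\frac\tau r\qquad(1\le i<s).
\end{equation}

The filtration with $F^{-2}=A$, $F^{-1}=A_2$ and $F^0=0$ is multiplicative, and it has $\rho(F)\ge-2r$. So \eqref{E:deficit} gives $D(A_2)\le2\eps$. On the other hand $c\le\tau/(2r^2)$, so $-y_1\ge\tau/(2rm')>0$, and \eqref{E:D} gives $rD(A_2)\ge\min(1,-y_1)$. As $2\eps r<1$, we conclude that
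$$\tau/m'\le4\eps r^2.$$
In particular $|y_j|\le2\tau/m'\le1$ for all $j$, and so $(1+y_j)^d\le1+dy_j+2^dy_j^2$. Substituting in \eqref{E:D} and using \eqref{E:polygon}, we get
$$rD(A_{i+1})\ge\frac d{m'}\Bigl(\frac\tau r-rc\Bigr)-2^{d+2}r\frac{\tau^2}{m'^2}\ge\frac\tau{m'}\Bigl(\frac1{2r}-2^{d+4}\eps r^3\Bigr)>0$$
for $1\le i<s$. The filtration given by \ref{L:hn} now contradicts \eqref{E:deficit}.

\smallskip
\emph{Step 5: conclusion.}
By Step 4, $A$ is $m$-regular, so the injection $\alpha$ is bijective. Hence $\theta\phi$ is surjective. Since $E$ and $A$ have the same Hilbert polynomial, $\theta$ is an isomorphism. Thus $x\in U$, and its algebra is $A$.

Suppose that $A$ is not semistable, and take $F$ as in \ref{P:witness}. It must satisfy \ref{L:m}(ii). By \eqref{E:mult} with $G=\Gamma_mF$, we have $(1+\eps)h_m(F)/P(m)\le\rho(F)/r$. If $\rho(F)=0$, this contradicts $h_m(F)>0$. If $\rho(F)\ge1$, it contradicts
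$$(1+\eps)\frac{h_m(F)}{P(m)}\ge(1+\eps)\Bigl(\frac{\rho(F)}r-\eta\Bigr)>\frac{\rho(F)}r.\qedhere$$
\end{proof}

\subsection{The proof of \ref{T:main}}

We use geometric invariant theory for $\GL(V)$ acting on a projective scheme over a Noetherian base, with a relatively ample linearization; see \cite{seshadri}, \cite{fvdk} and \cite[\S\S6.3, 8.3, 9.1]{alper}. The semistable and stable loci are open, and they are computed on geometric fibers by the Hilbert--Mumford criterion. The quotient stack of the semistable locus has a projective adequate moduli space, to which a power of the linearization descends as a relatively ample bundle. Two geometric points have the same image exactly when their orbit closures meet in the semistable locus. The stable locus is the preimage of an open subscheme, and its quotient stack has finite diagonal and has this subscheme as its coarse space.

By \ref{L:hn} and \ref{L:m}, every semistable algebra is represented in $U$. By \ref{L:hm}, \ref{P:forward} and \ref{P:backward}, $X^{ss}$ is an open subscheme of $U$, and its geometric points are exactly those with semistable algebra. So $\alg_P^{ss}=[X^{ss}/\GL(V)]$, which proves (1) and (4).

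The one-parameter subgroups of weight zero at a semistable algebra $A$ are those which induce a filtration $\Gamma_mF$, with $F$ multiplicative of weight $0$. Since $\overline{\Gamma_mF}=F$, such a subgroup is trivial if and only if $F$ is. So the two notions of stability agree, which proves (3). The limit under such a subgroup is the algebra $\gr_FA$. A one-parameter limit of a semistable point is semistable exactly when the weight is zero, and the closed orbit in an orbit closure is reached by a one-parameter subgroup \cite[Theorem 1.4]{kempf}. This proves (2).

The same arguments apply to any invariant closed subscheme of $X^{ss}$, since it is the semistable locus of its closure in $X$. The associative, commutative and Lie identities each ask that certain maps to $A$ vanish, their sources being tensor powers or the divided square of $A$. They are therefore closed conditions, as in \ref{N:quot}. It remains to treat units.

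\begin{lems}
Let $A$ be a family of semistable algebras over a Noetherian $S$-scheme $T$. The functor of units of $A$ is represented by a closed subscheme of $T$.
\end{lems}
\begin{proof}
The global sections of $A$ are represented by a scheme which is affine and of finite type over $T$ (apply \cite[7.7.6]{ega3} to $\pi_*A$). The units form a closed subscheme $T'$ of it. Since units are unique, $T'\to T$ is a monomorphism, and it suffices to show that it is proper.

So let $T$ be the spectrum of a discrete valuation ring with uniformizer $\varpi$, and suppose that the generic fiber has a unit. Write it as $\varpi^{-a}e$, with $e$ a global section of $A$ and $a\ge0$ minimal. If $a>0$, then $e$ generates a nonzero subsheaf $J$ of the geometric special fiber $A_k$, with $JA_k=A_kJ=0$. The filtration $F^0=A_k$, $F^1=J$, $F^2=0$ is multiplicative of weight $P_J\succ0$, which is impossible. Hence $a=0$, and $e$ is a unit by flatness.
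\end{proof}

This completes the proof of \ref{T:main}.

\section{Applications to orders and branchvarieties}

\subsection{Semistable associative algebras}

\begin{proof}[Proof of \ref{T:assoc}]
Let $J$ be a nonzero nilpotent ideal. Put $F^i=A$ for $i\le0$ and $F^i=J^i$ for $i>0$. This filtration is multiplicative of weight $\sum_{i>0}P_{J^i}\succ0$, so $A$ is not semistable.

For any multiplicative filtration $F$, the local sections of $F^1$ are nilpotent. If $A$ has no nonzero nilpotent sections, then $F^1=0$ and $w_F=-\sum_{i\le0}P_{A/F^i}$. This is negative unless $F$ is trivial. In the commutative case the nilpotent sections form a nilpotent ideal, which gives the last assertion.
\end{proof}

Now suppose that $Y$ is a scheme, and let $A$ be a pure associative unital algebra on $Y_k$. Let $\Lambda$ be the product of the stalks of $A$ at the generic points of its support. It is an Artinian ring, and it is semisimple exactly when $A$ has no nonzero nilpotent ideal. In that case write $\Lambda=\prod_\alpha\End_{D_\alpha}(W_\alpha)$, where $D_\alpha$ is a division ring and $W_\alpha$ is a right $D_\alpha$-vector space. Filtrations of the $W_\alpha$ by $D_\alpha$-subspaces give a multiplicative filtration
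$$G^i=\{a\in A:\ aW_\alpha^j\subset W_\alpha^{i+j}\text{ for all }\alpha,j\}$$
of $A$. We call such filtrations \emph{parabolic}.

\begin{props}\label{P:parabolic}
The algebra $A$ is semistable (resp.\ stable) if and only if $\Lambda$ is semisimple and $w_G\preceq0$ (resp.\ $w_G\prec0$) for every nontrivial parabolic filtration $G$.
\end{props}
\begin{proof}
The conditions are necessary by \ref{T:assoc} and the definition. Conversely, let $F$ be multiplicative, and let $F^j\Lambda$ be the induced filtration of $\Lambda$. Choose a $D_\alpha$-line $\ell_\alpha\subset W_\alpha$ and set $W_\alpha^j=F^j\Lambda\cdot\ell_\alpha$. This is a filtration of $W_\alpha$, because $\Lambda\ell_\alpha=W_\alpha$. The corresponding parabolic filtration satisfies $F^i\subset G^i$ for all $i$. So $w_F\preceq w_G$, with equality only if $F=G$. Both assertions follow.
\end{proof}

\subsection{Limits of orders}

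\begin{proof}[Proof of \ref{T:orders}]
A division order is pure and has no nonzero nilpotent sections, so it is stable by \ref{T:assoc}. The other assertions of the first paragraph follow from \ref{T:main}(1)--(3).

Apply \ref{T:main} to associative unital algebras. The moduli space is proper, so the $K$-point defined by $A_K$ extends to an $R$-point. An $R$-point of an adequate moduli space lifts to the stack, compatibly with a given lift over $K$, after a finite extension of $K$ and a corresponding extension of $R$ \cite[Theorem A.8]{ahlh}. This gives the semistable family. Its geometric special fiber has no nonzero nilpotent ideal by \ref{T:assoc}.

Any two semistable extensions induce the same map to the moduli space. So if one has stable special fiber, then both do, by \ref{T:main}(3). The stack of stable algebras has finite diagonal, so the identification of the generic fibers extends uniquely.
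\end{proof}

\subsection{Examples}

\begin{examples}\label{E:quantum}
Let $R=\Z_p[\zeta]$, with $\zeta$ a primitive $p$th root of unity. Let $B$ be the graded $R$-algebra generated by $x,y,z$ in degree $1$, with $xy=\zeta yx$ and $z$ central. The Veronese subring $\bigoplus_iB_{pi}$ is free of rank $p^2$ over the central subring $R[x^p,y^p,z^p]$. It defines a flat family of algebras $A$ on $\P^2_R$.

The geometric fibers of $B$ are domains, so those of $A$ are stable. The geometric generic fiber is an order in a symbol division algebra of degree $p$. The special fiber is commutative: it is the branchvariety given by the Frobenius map $\P^2\to\P^2$. By \ref{T:orders}, this is the only semistable limit. Thus a single irreducible component of the moduli space can contain both noncommutative orders and inseparable branchvarieties.
\end{examples}

\begin{examples}
Let $Y$ be a smooth complex variety, and let $A$ be a torsion free Lie algebra on $Y$ with semisimple generic stalk. If $F$ is multiplicative, then $F^i$ and $F^{1-i}$ are orthogonal for the Killing form. So $r(F^i)+r(F^{1-i})\le r$ for all $i$, and summing over $i\ge1$ gives $\rho(F)\le0$. Semistability is therefore tested on the filtrations with $\rho(F)=0$, which is the condition of \cite{gs}. Theorem \ref{T:main} allows in addition that the Killing form degenerate along a divisor.
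\end{examples}

\begin{examples}
Let $Y_k$ be reduced of pure dimension $d$. Every nonzero ideal sheaf of $Y_k$ is a stable algebra, in general without unit, by the proof of \ref{T:assoc}. So the stack of stable commutative associative algebras contains the ideals of subschemes as well as the structure sheaves of branchvarieties.
\end{examples}

The inequality in \ref{D:ss} makes sense without purity, and the proof of \ref{T:assoc} shows that among commutative rings it then selects all branchvarieties, equidimensional or not. It would be interesting to know whether it also gives proper moduli spaces of associative algebras with components of different dimensions.

\end{document}
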